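\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\adj}{\operatorname{adj}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mm}{\mathfrak m}


\begin{document}
\title{Surfaces with $K^2=\chi=2$ and $\ZZ/5$-Campedelli surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the irreducible components of two moduli spaces of surfaces of general type. Minimal surfaces with $K^2=\chi=2$ and no torsion form a single unirational family of dimension 16, and are simply connected. Hence the Gieseker space for these invariants has exactly two irreducible components. Numerical Campedelli surfaces with torsion group $\ZZ/5$ form a single unirational family of dimension 6, and have fundamental group $\ZZ/5$. Both proofs rest on a linear equation satisfied by the symmetric presentation of a canonical ring.
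\end{abstract}

\section{Introduction}

Minimal complex surfaces of general type with given invariants $\chi$ and $K^2$ are parametrized by Gieseker's moduli space $\mathcal M_{\chi,K^2}$. The components of this space are known in few cases, even when the invariants are very small. Typically one can construct a family under a genericity assumption, and the difficulty is to show that the surfaces violating the assumption do not fill further components.

Surfaces with $\chi=K^2=2$ go back to Enriques \cite{En}, whose examples are birational to octics in $\PP^3$. Catanese and Debarre \cite{CD} showed that the torsion group is $0$ or $\ZZ/2$, and that the surfaces with torsion form an irreducible family. For the surfaces without torsion they described the canonical ring by a symmetric matrix $\alpha$ subject to a nonlinear rank condition, and obtained a family of dimension 16. These surfaces were studied further by Catanese, Cragnolini and Oliverio \cite{CCO} and by Coughlan \cite{Co}. To our knowledge it has remained open whether there are other components. Dias and Rito \cite{DR} solved the rank condition, by computer, for the \'etale double covers of $\ZZ/2$-Godeaux surfaces, and proved that this 8-dimensional locus is irreducible.

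Surfaces with $p_g=0$ and $K^2=2$ are the numerical Campedelli surfaces, see the survey \cite{BCP}. Their algebraic fundamental group has order at most 9, and the cases of order 9 and 8 were classified by Mendes Lopes, Pardini and Reid \cite{MP,MPR}. Families with torsion group $\ZZ/5$ were constructed by Catanese \cite{Bab} and Supino \cite{Su}.

Here we show that the surfaces with $\chi=K^2=2$ and no torsion form one irreducible family. So $\mathcal M_{2,2}$ is the disjoint union of two irreducible components of dimension 16, with fundamental groups $0$ and $\ZZ/2$ (Theorem \ref{ThmA} and Corollary \ref{CorA}). We also show that the moduli space of $\ZZ/5$-Campedelli surfaces is irreducible and unirational of dimension 6, and that their fundamental group is $\ZZ/5$ (Theorem \ref{ThmB}). Nothing is assumed about the singularities of the canonical model or about the pluricanonical maps.

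The idea is to write $\alpha=\left(\begin{smallmatrix}h&q^T\\ q&a\end{smallmatrix}\right)$ and to fix the block $a$. The existence of a multiplication forces the linear condition $q\wedge M=0$ in $\Lambda^2M$, where $M=\coker a$. When the corank 2 locus of $a$ is finite, $\Lambda^2M$ is its canonical module, and duality lets us count the solutions even if this locus is very degenerate. As in \cite{DR}, we then use Kuranishi's lower bound for the number of moduli to discard the small strata. No computer calculation is needed.

Symmetric presentations of canonical rings are due to Ciliberto \cite{Ci} and Catanese \cite{Cat}. The relation between the submaximal minors of $a$ and the triple points of the projection appears in the work of Mond and Pellikaan \cite{MoP}.

\section{Results from Catanese--Debarre and others}\label{known}

The following facts are used without proof. Throughout, $S$ is a minimal surface of general type and $X$ is its canonical model.

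\begin{itemize}
\item[(1)] Every irreducible component of $\mathcal M_{\chi,K^2}$ has dimension at least $10\chi-2K^2$, and surfaces in the same connected component are diffeomorphic (see \cite{Mod}).

\item[(2)] If $S$ is regular, its canonical ring $R$ is Gorenstein, with canonical module $R(1)$ (see \cite{Cat}).

\item[(3)] If $\chi=K^2=2$, then $S$ is regular with $p_g=1$, and $|2K_S|$ has no base points. The torsion group is $0$ or $\ZZ/2$. The surfaces with torsion have fundamental group $\ZZ/2$ and form an irreducible family of dimension 16 (see \cite{Bo,CD}).

\item[(4)] A smooth bidouble cover of $\PP^1\times\PP^1$ branched on curves of bidegrees $(1,1)$, $(3,1)$, $(1,3)$ has $\chi=K^2=2$ and is simply connected \cite[Section 2]{Mod}.

\item[(5)] A numerical Campedelli surface has finite algebraic fundamental group, so its \'etale covers are regular. There is one with fundamental group $\ZZ/5$ (see \cite{BCP,Bab}).

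\item[(6)] Let $P$ be the homogeneous coordinate ring of $\PP^3$ and $a$ a symmetric $n\times n$ matrix of linear forms. Let $I$ be the ideal of its minors of order $n-1$, and suppose that $\Sigma=V(I)$ is finite. Then $P/I$ has the resolution \cite{Jo}
$$0\to P(-n-1)^{\binom n2}\to P(-n)^{n^2-1}\to P(-n+1)^{\binom{n+1}2}\to P.$$
The first three terms consist of skew, traceless and symmetric matrices, and the maps are $B\mapsto aB$, $C\mapsto Ca+aC^T$ and $D\mapsto\operatorname{tr}(D\adj a)$.

Hence $\Sigma$ has length $\binom{n+1}3$, and $P_k\to H^0(\OO_\Sigma(k))$ is onto for $k\ge n-2$. The transpose of the first map presents $\Lambda^2M$, where $M=\coker a$ is generated in degree $0$. So $(\Lambda^2M)(n-3)$ is the canonical module of $P/I$.

\item[(7)] Let $f:S\to\PP^1$ be a genus 2 fibration and $V_k=f_*\omega_{S/\PP^1}^k$. Then $\deg V_1=\chi+1$, and $S^2V_1\subset V_2$ has colength $\ell=K^2-2\chi+6$. This inclusion determines the equation $(\det V_1)^2\to S^2V_2$ of the conic bundle which is the relative bicanonical image of $S$. The surface is determined by the inclusion together with a nonzero section, up to scalars, of
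$$\mathcal B=\coker\bigl((\det V_1)^2\otimes V_2\to S^3V_2\bigr)\otimes\OO(-2\deg V_1-2\ell)$$
(see \cite[Theorem 4.13]{CP}).

\item[(8)] An integral projective surface whose general hyperplane section has geometric genus at most 1 is either rational, or ruled by lines over an elliptic curve \cite{Cas}.
\end{itemize}

\section{The matrix $\alpha$}

Let $A$ be a graded polynomial ring in four variables, with fraction field $\mathbb K$. Let $R$ be a graded Gorenstein domain of dimension 3 which is a finite $A$-algebra, with minimal homogeneous generators $v_0=1,v_1,\dots,v_n$ as a module. Let $F$ be the free module with corresponding basis $e_0,\dots,e_n$.

The $R$-module $\operatorname{Ext}^1_A(R,A)=\operatorname{Hom}_A(R,\mathbb K/A)$ is free of rank one. Choose a homogeneous generator $\tau$, and a symmetric homogeneous matrix $\Theta$ over $\mathbb K$ lifting $(\tau(v_iv_j))$. A choice of the variables of $A$, of the $v_i$, of $\tau$ and of $\Theta$ will be called a \emph{frame}. The first part of the next lemma is Catanese's \cite{Cat}. We include a proof because we do not assume that $R$ is birational to the image of $A$.

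\begin{lemma}\label{sym}
The matrix $\alpha=\Theta^{-1}$ is a minimal presentation of $R$. For $j\ge1$, multiplication by $v_j$ lifts to a homogeneous endomorphism $T_j$ of $F$ such that $T_je_0=e_j$ and $T_j\alpha$ is symmetric.
\end{lemma}

\begin{proof}
Let $\gamma$ be a minimal presentation of $R$. It is square, since $R$ is Cohen--Macaulay, and $\gamma^T$ is a minimal presentation of $\operatorname{Ext}^1_A(R,A)$. The matrix $\beta=\gamma^T\Theta$ has entries in $A$ and induces the isomorphism $R\to R\tau$, so it is invertible over $A$. Then $\alpha=\alpha^T=\gamma(\beta^T)^{-1}$ is also a minimal presentation.

Take any lift $T$ of $v_j$ with $Te_0=e_j$. The matrix $\Theta T$ is symmetric modulo $A$, so $\Theta T-H$ is symmetric for some strictly upper triangular $H$ over $A$. Put $T_j=T-\alpha H$.
\end{proof}

Write
$$\alpha=\begin{pmatrix}h&q^T\\ q&a\end{pmatrix},\qquad T_je_i=\begin{pmatrix}N^{ij}\\ L^{ij}\end{pmatrix}\quad(1\le i,j\le n),$$
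with $q,L^{ij}\in A^n$. Denote by $f_1,\dots,f_n$ the basis of $A^n$, by $\rho_i$ the columns of $a$, and by $M$ the cokernel of $a$. The symmetry of $T_j\alpha$ says that
\begin{align}
&f_j\wedge q+\textstyle\sum_iL^{ij}\wedge\rho_i=0,\tag{E1}\\
&\textstyle\sum_iN^{ij}\rho_i=hf_j+\sum_iq_iL^{ij}.\tag{E2}
\end{align}
If $v_iv_j$ has smaller degree than the first column of $\alpha$, as will always be the case below, commutativity gives $\omega^{ijl}=-\omega^{jil}\in A$ with
\begin{equation}
L^{ij}-L^{ji}=\textstyle\sum_l\omega^{ijl}\rho_l,\qquad N^{ij}-N^{ji}=\sum_l\omega^{ijl}q_l.\tag{E3}
\end{equation}
Given symmetric $n\times n$ matrices $H^j$, we may add $\sum_lH^j_{il}(q_l,\rho_l)$ to $(N^{ij},L^{ij})$. This is just another choice of the $T_j$, and we call it a \emph{trivial change}.

Equation (E1) implies
$$q\wedge M=0\quad\text{in }\Lambda^2M.$$

\begin{lemma}\label{fibre}
If $a$ has corank $c\ge2$ at a point $p$, then $q(p)$ is in the image of $a(p)$, and the fibre of $R$ at $p$ has length $c+1$.
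\end{lemma}

\begin{proof}
The first claim follows from $q\wedge M=0$. So the fibre of $R/(A\cdot1)=\coker(q,a)$ has dimension $c$. The fibre of $R$ is then a nonzero ring, in which $1\ne0$.
\end{proof}

For the rest of this section let $\chi=K^2=2$, and let $R$ be the canonical ring. Choose bases $x$ of $R_1$ and $y_0=x^2,y_1,y_2,y_3$ of $R_2$, and put
$$A=\CC[x,y_1,y_2,y_3]\supset P=\CC[y_0,y_1,y_2,y_3].$$
By Section \ref{known} (3), $R$ is finite over $A$. Let $C\subset X$ be the curve $x=0$. A subscript $0$ will denote restriction to $y_0=0$.

\begin{proposition}\label{shape}
One of the following holds.
\begin{itemize}
\item[{\rm(N)}] The module $R$ is generated by $1$ and $z_1,\dots,z_4\in R_3$, and $a_0$ has corank at most 1 at every point of the plane.
\item[{\rm(H)}] The module $R$ has one more generator $t\in R_4$. We have $Q_0\ne0$ and $a_0m=Q_0\cdot{\rm Id}$ for a matrix $m$ of linear forms, and $a_0$ has rank 2 at every point of the conic $Q_0=0$.
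\end{itemize}
Here, respectively,
$$\alpha=\begin{pmatrix}h&xq^T\\ xq&a\end{pmatrix},\qquad
\alpha=\begin{pmatrix}h&xq^T&Q\\ xq&a&xe\\ Q&xe^T&0\end{pmatrix},$$
where $a$ is $4\times4$ and $h,q,Q,a,e$ have entries of degrees $4,2,2,1,0$ in $P$.
\end{proposition}

\begin{proof}
For general $y_1,y_2$, the ring $R/(x,y_1,y_2)$ is Artinian Gorenstein, of dimensions $1,1,4,1,1$ in degrees $0,2,3,4,6$. Its socle is a multiple of $y_3$. We get the first set of generators if $y_3^2\ne0$ in this ring, and the second otherwise. The entry $\alpha_{ij}$ has degree $8-\deg v_i-\deg v_j$ in $A$, which gives the shape of $\alpha$.

The odd part of $R/xR$ is $\coker a_0$, and it defines an invertible sheaf on $C$. In case (N) the even part is cyclic, so $C$ is a plane curve and the claim follows. In case (H) the even part is presented by $\left(\begin{smallmatrix}h_0&Q_0\\ Q_0&0\end{smallmatrix}\right)$, so $Q_0\ne 0$. As $Q_0$ annihilates $R/xR$, the matrix $m$ exists and $Q_0$ divides $h_0$. Hence $C$ is flat of degree 2 over the conic, and $\coker a_0$ is locally free of rank 2 on the conic.
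\end{proof}

Case (H) is that of a hyperelliptic canonical curve. Versions of the next normal form can be found in \cite{CCO} and \cite[Proposition 3]{DR}.

\begin{proposition}\label{normal}
In case {\rm(H)} the conic $Q_0=0$ is reduced. For some decomposition $\CC^4=W_1\oplus W_2$ into planes,
$$a_0=\begin{pmatrix}0&Y\\ Y^T&0\end{pmatrix},$$
where the entries of $Y$ span $\langle y_1,y_2,y_3\rangle$ and $\det Y$ is proportional to $Q_0$.
\end{proposition}

\begin{proof}
We may take $Q_0=y_3^2-d_1y_1^2-d_2y_2^2$, with $d_1\ge d_2$ in $\{0,1\}$. Then $a_0=\beta(y_3+y_1E_1+y_2E_2)$, where $\beta$ is a nondegenerate symmetric form and the $E_i$ are self-adjoint for $\beta$. The existence of $m$ gives $E_i^2=d_i$ and $E_1E_2=-E_2E_1$.

Suppose $d_1=d_2=0$. Then every nonzero combination of $E_1,E_2$ has rank 2. If $E_1E_2v\ne0$, the vectors $v,E_1v,E_2v,E_1E_2v$ form a basis and $E_1E_2$ has rank 1. This is impossible, because $E_1E_2$ is skew-adjoint. So $E_1E_2=0$, and both $E_i$ are maps $\CC^4/U\to U$ with $U=\ker E_1$. Some combination then has rank less than 2, a contradiction.

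Thus $d_1=1$. The eigenspaces $U^\pm$ of $E_1$ are orthogonal planes, and $E_2$ maps each into the other. We choose bases $u^\pm,v^\pm$ of $U^\pm$ made of isotropic vectors. If $d_2=1$, take $u^-=E_2u^+$ and $v^-=E_2v^+$. If $d_2=0$, then $E_2$ has rank 2, so its two mutually adjoint blocks have rank 1. Their images are isotropic, and we take them to be $\langle u^-\rangle$ and $\langle v^+\rangle$. In both cases $W_1=\langle u^+,u^-\rangle$ and $W_2=\langle v^+,v^-\rangle$ are isotropic and stable under the $E_i$. The claims on $Y$ follow from the description of the rank of $a_0$.
\end{proof}

\section{The equations}\label{equations}

In this section $a$ is any symmetric $n\times n$ matrix of linear forms on $\PP^3$, and $M,I,\Sigma$ are as in Section \ref{known} (6). We call $a$ \emph{proper} if $\Sigma$ is finite and $\det a\ne0$. For $n=3$ the second condition follows from the first, since a net of singular conics contains a double line.

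Let $(n,r)$ be one of $(3,1)$, $(4,1)$, $(5,2)$. Denote by $\mathcal L(a)$ the vector space of triples $(q,L,\omega)$, with entries of degrees $r+1$, $r$, $r-1$ in $P$, that satisfy (E1) and the first equation of (E3). In case (N), dividing the original $q,L,\omega$ by $x$ gives an element of $\mathcal L(a)$.

For $a$ proper and $p\in\Sigma$, put
$$\overline M_p=M_p/\{u: u\wedge M_p=0\},\qquad c_p=\length\overline M_p,\qquad\sigma_p=\length\OO_{\Sigma,p}.$$
If $a(p)$ has corank 3, then $M_p$ is presented by a symmetric $3\times3$ matrix. Its entries generate an ideal $J$, whose colength we denote by $j_p$. Since $I_p\subset J^2$, we have $\sigma_p\ge4$, $8$ or $12$ when $j_p=1$, $j_p=2$ or $j_p\ge3$, respectively. At a point of higher corank $\sigma_p\ge10$.

\begin{proposition}\label{count}
Let $a$ be proper. The map $P_{r+1}^n\to\bigoplus_p\overline M_p$ is onto, with kernel $\{q:q\wedge M=0\}$. Moreover:
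\begin{itemize}
\item[{\rm(a)}] if $a(p)$ has corank 2, then $c_p=2\sigma_p$;
\item[{\rm(b)}] if $a(p)$ has corank 3 and $j_p\le2$, then $c_p\ge2\sigma_p-2j_p$;
\item[{\rm(c)}] if $n=4$ and $a(p)=0$, then $c_p\ge14$.
\end{itemize}
\end{proposition}

\begin{proof}
By Section \ref{known} (6), the module $\Lambda^2M$ has depth 1 and is killed by $I$, and $P_{r+1}$ surjects onto $H^0(\OO_\Sigma(r+1))$. This proves the first assertion. At a point of corank 2, $M\otimes\OO_\Sigma$ is free of rank 2, which gives (a).

Fix $f\in M_p$ and let
$$\mathcal N=\Lambda^2(M_p/f)=\Lambda^2M_p/(f\wedge M_p).$$
The map $u\mapsto u\wedge f$ sends $\overline M_p$ onto $f\wedge M_p$. Its kernel contains the submodule generated by $f$, which is $\OO_{\Sigma,p}/\Ann(f\wedge M_p)$. As $\Lambda^2M_p$ is the dualizing module of $\OO_{\Sigma,p}$, it has length $\sigma_p$, and $\Ann(f\wedge M_p)$ is dual to $\mathcal N$. Therefore
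\begin{equation}\label{key}
c_p\ge2\sigma_p-2\length\mathcal N.
\end{equation}

In case (b) the ideal $J$ has three generators. So a nontrivial constant combination of the six entries of the local matrix lies in $\mm J$. After a change of basis this combination involves the entry $(1,1)$, and the other five entries generate $J$. For $f=f_1$ we get $\mathcal N=\OO_{\PP^3,p}/J$.

In case (c) the matrix $a$ involves three variables, and $O=\OO_{\Sigma,p}$ is the polynomial ring in these variables modulo $\mm^3$. Its dual $\Lambda^2M_p$ is generated by $\Lambda^2\CC^4=O_2^*$. For $0\ne f\in\CC^4$, the ideal $\Ann(f\wedge M_p)$ contains exactly three independent quadrics. If it contains a linear form $\ell\ne0$, then $f\wedge\CC^4=(\ell O_1)^\perp$. The spaces $f\wedge\CC^4$ are parametrized injectively by $\PP^3$, while $\ell$ varies in $\PP^2$. So $\mathcal N$ has length 3 for general $f$.
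\end{proof}

\begin{lemma}\label{unique}
If $a$ is proper, the elements of $\mathcal L(a)$ with $q=0$ are those with $L^{ij}=\sum_lH^j_{il}\rho_l$ for symmetric matrices $H^j$.
\end{lemma}

\begin{proof}
Let $q=0$. The classes of the $L^{ij}$ in $M$ are symmetric in $i,j$, and (E1) gives $\sum_ia_{il}L^{ij}=0$ in $M$. Outside $\Sigma$ we can locally diagonalize $a$ with $n-1$ units on the diagonal. It follows that $L^{ij}=(\adj a)_{ij}\gamma$ in $M$, for a unique local section $\gamma$. These sections glue, and they extend over $\Sigma$ because $M$ is Cohen--Macaulay of dimension 3. We obtain an element of $M$ of degree $r-n+1<0$, so $\gamma=0$.

Hence $L^{ij}=\sum_lH^j_{il}\rho_l$ for some $H^j$. Now (E1) says that $aH^ja$ is symmetric, which holds exactly when $H^j$ is.
\end{proof}

\begin{corollary}\label{line}
Let $n=4$ or $5$, and let $a$ be proper. Suppose that two framed rings give elements of $\mathcal L(a)$ with the same $q$, and that their entries $h$ have degree $n$ in $P$. Then these entries differ by a constant multiple of $\det a$. If they are equal, the framed rings are isomorphic.
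\end{corollary}

\begin{proof}
After a trivial change, $L$ and $\omega$ agree. By (E2) the differences satisfy $a\,\delta N=\delta h\cdot{\rm Id}$. The entries of $\adj a$ have no common factor, so $\delta N=s\adj a$ and $\delta h=s\det a$ with $s\in P$, of degree $0$. If $s=0$, then $\alpha$ and all the $T_j$ agree.
\end{proof}

For $n=3$ we also need matrices that are not proper. Consider the condition
\begin{itemize}
\item[$(*)$] for some $w\in\CC^3$, the three entries of $aw$ are linearly independent.
\end{itemize}
If it fails, the conics $w^Ta(y)w$ define a rational map on $\PP^2$ whose image has dimension at most 1. Then they span at most a pencil, or they are composed with a pencil of lines. So $a$ vanishes on a line of $\PP^3$, or has a constant kernel vector.

\begin{lemma}\label{three}
Let $n=3$.
\begin{itemize}
\item[{\rm(a)}] If $a$ is proper, then $\dim\mathcal L(a)\le42$, and $\dim\mathcal L(a)=40$ if $a$ vanishes at no point.
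\item[{\rm(b)}] If $(*)$ holds, then $\dim\mathcal L(a)\le43$, and the entries of $\adj a$ have no common factor.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Here $\Sigma$ has length 4. By Proposition \ref{count}, the vector $q\in P_2^3$ is subject to 8 conditions, or to at least 6 if $a$ vanishes somewhere. Lemma \ref{unique} adds 18 parameters. This gives the upper bounds 40 and 42. The lower bound 40 is not used below; it holds because $\mathcal L(a)$ is cut out by at most $107$ independent equations in $147$ unknowns.\footnote{In detail, off $\Sigma$ the equations are solvable for every $q$, and at a point of corank 2 they are solvable when $q\wedge M=0$. The local solutions glue, modulo trivial changes, because the sheaf of $M$ has no intermediate cohomology.}

(b) Choose coordinates so that the first row of $a$ is $(y_1,y_2,y_3)$. Multiply $y_1$ by $\epsilon^2$ and the other variables by $\epsilon$, and divide the first row and column by $\epsilon$. As $\epsilon\to0$, the lower $2\times2$ block tends to zero. By semicontinuity we may assume that it is zero. Then $y_2^2$ and $y_3^2$ are cofactors, up to sign.

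There are 9 parameters in $\omega$, so it suffices to bound by 34 the dimension of the solutions with $L^{ij}=L^{ji}$. Equation (E1) reads
\begin{align*}
y_2L^{1j}_3-y_3L^{1j}_2&=\delta_{j2}q_3-\delta_{j3}q_2,\\
y_1L^{1j}_k-y_kL^{1j}_1+y_2L^{2j}_k+y_3L^{3j}_k&=\delta_{j1}q_k-\delta_{jk}q_1\qquad(k=2,3).
\end{align*}
The equations with $j\ge2$ express $q$ in terms of $L$. Those with $j=1$ give $(L^{11}_2,L^{11}_3)=c(y_2,y_3)$ with $c\in\CC$, and then determine $L^{11}_1$. The three forms $L^{jk}_1$ with $j,k\ge2$ contribute 12 parameters. The twelve remaining forms satisfy
\begin{align*}
y_1L^{12}_3+y_2L^{22}_3+y_3(L^{23}_3-L^{12}_1)&=0,\\
y_1L^{13}_2+y_2(L^{23}_2-L^{13}_1)+y_3L^{33}_2&=0,\\
y_1(L^{12}_2-L^{13}_3)+y_2(L^{22}_2-L^{12}_1-L^{23}_3)+y_3(L^{23}_2+L^{13}_1-L^{33}_3)&=0.
\end{align*}
The nine coefficients are independent combinations of the twelve forms, and each equation has a 3-dimensional space of solutions. The total is at most $1+12+(9+12)=34$.
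\end{proof}

\section{The hyperelliptic case}

Again let $\chi=K^2=2$. All the parameter spaces that follow are constructible sets.

\begin{lemma}\label{genus2}
The surfaces with a genus 2 fibration depend on at most 15 moduli.
\end{lemma}

\begin{proof}
We use Section \ref{known} (7). Since $S$ is regular, the base is $\PP^1$ and $V_1=\OO(1)\oplus\OO(2)$. Also $\ell=4$. The inclusions $S^2V_1\subset V_2$ lie in an irreducible Quot scheme of dimension 12. The 6-dimensional automorphism group of the ruled surface $\PP(V_1)$ acts on the data. The stabilizers are finite, because $\operatorname{Aut}(S)$ is finite.

The bundle $E=V_2(-4)=f_*\OO(2K_S)$ has degree 1 and $H^1(E)=0$. At least two of its summands have sections, as $|2K_S|$ is free. So its splitting type is $(0,0,1)$, $(-1,1,1)$ or $(-1,0,2)$. The general point of the Quot scheme gives the first type. We have
$$0\to E(-4)\to (S^3E)(-2)\to\mathcal B\to0.$$

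For the first type, $h^0((S^3E)(-2))=4$ and $h^1(E(-4))=8$. The general conic is irreducible, so its equation is nonzero modulo the summand $\OO(1)$. Hence multiplication by this equation,
$$\CC^2\otimes H^1(\OO(-4))\to S^3\CC^2\otimes H^1(\OO(-2)),$$
has rank at least 2. So $h^0(\mathcal B)\le10$, and there are at most $12+9-6=15$ moduli.

Otherwise $E=\OO(-1)\oplus U$. In the equation of the conics, the square of the coordinate corresponding to $\OO(-1)$ has a constant coefficient, which is nonzero because $|2K_S|$ is free. Thus $\mathcal B=(S^3U)(-2)\oplus(S^2U)(-3)$, which has 8 or 11 sections. There are at most $11+10-6=15$ moduli.
\end{proof}

\begin{lemma}\label{pencil}
Suppose that some pencil in $|2K_S|$ has a fixed part $Z$ with $K_SZ\ge2$. Then $S$ has torsion or a genus 2 fibration. This applies if the bicanonical map of $X$ has fibres of length 4 over the general point of a line.
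\end{lemma}

\begin{proof}
An irreducible component $D$ of a general member of the moving part has $K_SD\le2$, $D^2\ge0$ and $h^0(D)\ge2$. By parity and the index theorem, $K_SD=2$ and $D^2\in\{0,2\}$. If $D^2=0$ we have a genus 2 fibration. If $D^2=2$, then $D-K_S$ is numerically trivial, and it is not zero since $p_g=1$. For the last claim, take the planes through the line.
\end{proof}

\begin{proposition}\label{hyp}
The surfaces of type {\rm(H)} without torsion depend on at most 15 moduli.
\end{proposition}

\begin{proof}
By Lemma \ref{genus2} we may discard the surfaces to which Lemma \ref{pencil} applies. If $e=0$, then $X$ is a quadruple cover of the quadric $Q=0$, and is discarded. So we can use only frames with $e=(0,0,0,1)^T$. Write
$$a=\begin{pmatrix}a'&b\\ b^T&a_{44}\end{pmatrix},\qquad q=\begin{pmatrix}q'\\ q_4\end{pmatrix},\qquad a'=a_0'+y_0a_1'.$$

\noindent{\bf Step 1: we may assume that $a'$ satisfies $(*)$.}\\
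Suppose that $a_0'$ has a constant kernel vector $w$, which we view in $e^\perp\subset\CC^4$. Then $a_0w=\ell e$ for a linear form $\ell$. Multiplying by $m$ shows that $Q_0=\ell\ell'$. The relations $a_0z=0$ on $C$ give $\ell z_4\in xR$, and then $Q+xz_4=0$ gives $\ell^2\ell'\in x^2R$. Let $C'$ be the part of $C$ over the line $\ell'=0$. It has $K_XC'=1$, and $2C'$ is fixed in the pencil $\langle x^2,\ell'\rangle$. So $S$ is discarded.

If there is no such $w$ and $(*)$ fails, then $a'$ vanishes on a line. This line is not in the plane $y_0=0$, for otherwise $\det a_0'$ would be a nonzero cube divisible by the reduced conic $Q_0$. At its general point the lower $5\times5$ block of $\alpha$ has corank 3. By Lemma \ref{fibre} the fibre has length 4, and $S$ is discarded.

\medskip\noindent{\bf Step 2: reduction to $\mathcal L(a')$.}\\
Compare the last row and the last column of $T_j\alpha$ modulo $x$. We see that, for $i,j\le4$, the coefficient of $t$ in $T_je_i$ is $m_{ij}$ modulo $y_0$. Over $A[1/x]$, the last two columns of $\alpha$ eliminate two generators:
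\begin{equation}\label{elim}
z_4=-Q/x,\qquad t=-q_4+a_{44}Q/x^2-\textstyle\sum_{i\le3}b_iz_i/x.
\end{equation}
These columns span the $\Theta$-orthogonal complement of $F'=\langle e_0,\dots,e_3\rangle$. So the resulting presentation $\alpha'$ of $R[1/x]$ is the inverse of $\Theta|_{F'}$, and the projection of $T_j|_{F'}$ to $F'$ is still self-adjoint. Therefore (E1)--(E3) hold with $n=3$ for the matrix $a'$, with $q$, $L^{ij}$, $N^{ij}$, $\omega$ replaced by
$$xq'-Qb/x,\qquad xL^{ij}-m_{ij}b/x,\qquad N^{ij}+m_{ij}a_{44}Q/x^2,\qquad x\omega.$$
The new $L^{ij}$, $N^{ij}$, $\omega$ have degrees $1$, $3$, $0$ in $P$.

Fix $a$, $Q$ and $q_4$. Subtracting two solutions, we see that the triples $(q',L,\omega)$ lie in one coset of $\mathcal L(a')$. If two triples agree, then $\delta N$ is symmetric and $a'\delta N$ is scalar. By Lemma \ref{three} (b), $\delta N=s\adj a'$ for a linear form $s$. If $s=0$, the rings $R[1/x]$ agree, and by (\ref{elim}) so do the framed rings $R$.

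We now count. The choices of $x$, the $y_i$, the $z_i$, $t$, $\tau$ and $\Theta$ depend on
$$1+12+32+14+1+1=61$$
parameters. The graded automorphism group of $R$ has dimension 1, and the normalization of $e$ imposes 4 conditions. The trivial changes add 18 parameters. They act freely, since $a'$ has no constant kernel vector. So each surface accounts for 74 parameters.

On the other side, $(a_0,Q_0)$ lies in the irreducible family of Proposition \ref{normal}, with $8+12+1=21$ parameters. The remaining coefficients of $a$, $Q$ and $q_4$ give $10+4+10$ more, and $s$ gives 4. Consider a set of codimension $k$ in the space of these parameters, on which $\dim\mathcal L(a')\le\lambda$. It yields at most
$$49-k+\lambda-74=15+(\lambda-40)-k$$
moduli. By Lemma \ref{three} it remains to prove two things: the locus where $a'$ vanishes at a point has codimension at least 2, and the locus where the scheme $\Sigma'$ of $a'$ is infinite has codimension at least 3.

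\medskip\noindent{\bf Step 3: the codimensions.}\\
The vanishing of $e$ on $W_1$, or on $W_2$, is an irreducible condition of codimension 2. In the second case we can have
$$a'=\begin{pmatrix}0&Y_{21}&Y_{22}\\ Y_{21}&y_0&0\\ Y_{22}&0&y_0\end{pmatrix},$$
and $\Sigma'$ is finite for general $Y$. The first case is symmetric. So both claims hold on these loci.

Otherwise there are bases $u_1,u_2$ of $W_1$ and $v_1,v_2$ of $W_2$ such that $e^\perp=\langle u_1+v_1,u_2,v_2\rangle$. In this basis
$$a_0'=\begin{pmatrix}2Y_{11}&Y_{21}&Y_{12}\\ Y_{21}&0&Y_{22}\\ Y_{12}&Y_{22}&0\end{pmatrix}.$$
This is a net of conics $\mathcal E\subset\langle w_1^2,w_1w_2,w_1w_3,w_2w_3\rangle$, and $w_1^2$ is the only square it can contain. The matrix $a'$ vanishes at a point only if $a_1'\in\mathcal E$, which has codimension 3.

Suppose that $a_1'\notin\mathcal E$ and that $\Sigma'$ is infinite. A curve on the Veronese surface that spans at most a $\PP^3$ is a conic. So $\mathcal E+\CC a_1'$ contains $S^2U$, for a 2-dimensional space $U$ of linear forms. The pencil $\mathcal E\cap S^2U$ contains a square. Hence $w_1^2\in\mathcal E$, which is one condition on $Y$, and the pencil is $w_1U$. Now either $U$ is determined by $\mathcal E$, and $a_1'\in\mathcal E+S^2U$ gives two more conditions, or $\mathcal E=w_1\langle w_1,w_2,w_3\rangle$. In the last case $Y_{22}=0$, which has codimension 3.
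\end{proof}

\section{The moduli space $\mathcal M_{2,2}$}

\begin{theorem}\label{ThmA}
The moduli space of minimal surfaces of general type with $\chi=K^2=2$ and no torsion is irreducible and unirational of dimension 16.
\end{theorem}

\begin{proof}
This space is a nonempty union of connected components of $\mathcal M_{2,2}$. By Section \ref{known} (1), each of its irreducible components has dimension at least 16. By Proposition \ref{hyp}, the general point of each is of type (N).

Let $\mathcal A$ be the set of matrices $\alpha$ of framed surfaces of type (N). For these, $\Sigma$ does not meet the plane $y_0=0$, so $a$ is proper. By Corollary \ref{line}, $\alpha$ determines the framed surface, and each fibre of the map $\alpha\mapsto(a,q)$ lies in a line $h+\CC\det a$. The lift $\Theta$ is unique, because its entries have negative degree. So each surface accounts for $1+12+32+1-1=45$ parameters. Thus every component of the moduli space is dominated by a component of $\mathcal A$ of dimension at least 61.

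Both $a$ and $q$ vary in spaces of dimension 40, and $\Sigma$ has length 10. In particular $\sum j_p\le2$, where the sum is over the points of corank 3. Matrices of rank 1 have codimension 6, and subschemes of $\PP^3$ of length $j\le2$ depend on $3j$ parameters. So $\sum j_p=j$ imposes at least $3j$ conditions on $a$. Proposition \ref{count} gives the following upper bounds.
$$\begin{array}{l|c|c|c}
&a&q&\alpha\\ \hline
\text{corank at most 2 everywhere}&40&20&61\\
\sum j_p=1&37&22&60\\
\sum j_p=2&34&24&59\\
a\text{ vanishes at a point}&33&26&60
\end{array}$$

Only the first row can contain a component of dimension at least 61. There the pairs $(a,q)$ with $q\wedge M=0$ form a vector bundle of rank 20 over an open subset of $\CC^{40}$. Such a component must dominate this bundle, and be dense in the line over its general point. Therefore it is unique, and it is rational of dimension 61.
\end{proof}

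\begin{corollary}\label{CorA}
The space $\mathcal M_{2,2}$ is the disjoint union of two irreducible components of dimension 16. The surfaces in one are simply connected, and those in the other have fundamental group $\ZZ/2$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{ThmA} with Section \ref{known} (1), (3) and (4).
\end{proof}

The \'etale double cover of a $\ZZ/2$-Godeaux surface has no torsion, since otherwise the Godeaux surface would have an abelian \'etale cover of degree 4. So Corollary \ref{CorA} contains the theorem of \cite{DR} that these Godeaux surfaces have fundamental group $\ZZ/2$.

\section{$\ZZ/5$-Campedelli surfaces}

Now let $S$ be the \'etale cover, with group $G=\ZZ/5$, of a numerical Campedelli surface with torsion group $\ZZ/5$. It is regular, with $K_S^2=10$ and $p_g=4$. We identify the characters of $G$ with $\ZZ/5$. By Riemann--Roch, $R_1$ has a basis $y_1,\dots,y_4$ with $y_k$ of character $k$, and each eigenspace of $R_2$ has dimension 3. Put $A=P=\CC[y_1,\dots,y_4]$. The fixed points of $G$ in $\PP^3$ are the coordinate points $p_1,\dots,p_4$. Since $G$ is cyclic and acts freely on $S$, the intersection number of two invariant divisor classes is divisible by 5.

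\begin{lemma}\label{camp}
The system $|K_S|$ has no base points. The $P$-module $R$ is minimally generated by $1$ and elements $z_i\in R_2$ of character $-i$, for $i\in\ZZ/5$. In the matrix $\alpha$, the entry $h$ is an invariant quintic, $q_i$ is a cubic of character $i$, and $a_{ij}$ is a linear form of character $i+j$.
\end{lemma}

\begin{proof}
If $|K_S|$ were composed with a pencil $|D|$, we would have $10\ge3K_SD\ge15$. So the canonical image is a surface. Its degree times the degree of the map is divisible by 5. If this product is 5, then $S$ is birational to a quintic, which has canonical singularities because $p_g=4$. This gives $K_S^2=5$, a contradiction. So the product is 10, and $|K_S|$ is free.

The image is not a quadric. Otherwise a ruling would give an invariant pencil $|D|$ with $K_SD=5$. Then $D^2$ would be odd, hence at least 5, against the index theorem.

Modulo three general linear forms, $R$ is Gorenstein with Hilbert function $1,1,6,1,1$. The remaining linear form has nonzero square, as there is no quadric. By duality its multiples fill degrees 3 and 4. Each eigenspace of $P_2$ has dimension 2, so the generators are as stated. The entry $\alpha_{ij}$ has degree $5-\deg v_i-\deg v_j$, and $\Theta$ is unique. Finally $\tau$ is invariant, because $dy_1\wedge\dots\wedge dy_4$ is.
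\end{proof}

From now on we use only such frames, and we index $a$, $q$ and the $f_i$ by $0,\dots,4$. The matrix $a$ has 12 coefficients and $q$ has 20.

The matrix $a(p_k)$ is the sum of a $1\times1$ block and two antidiagonal $2\times2$ blocks. The fibre of $X$ over $p_k$ has length divisible by 5. So by Lemma \ref{fibre}, the corank of $a(p_k)$ is $0$, $1$ or $4$. In the last case we call $p_k$ \emph{special}. At most one point is special. Indeed, $a$ would have corank 3 along the line joining two of them, and the preimage of this line would give an invariant curve of degree 4.

After an automorphism of $G$ and a rescaling of the $y_k$ and $z_i$, we get
\begin{equation}\label{five}
a=\begin{pmatrix}
0&y_1&y_2&y_3&\varepsilon y_4\\
y_1&d_2y_2&y_3&\varepsilon y_4&0\\
y_2&y_3&d_4y_4&0&y_1\\
y_3&\varepsilon y_4&0&d_1y_1&y_2\\
\varepsilon y_4&0&y_1&y_2&d_3y_3
\end{pmatrix}.
\end{equation}
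Here $\varepsilon=1$ if no point is special, while $\varepsilon=0$ and $d_4=1$ if $p_4$ is special. The rescaling is possible because the weights of the eight off-diagonal coefficients are linearly independent. For $\varepsilon=1$, the automorphisms of $G$ preserve this form and permute the $d_k$ transitively. With $d=d_1d_3$ we have
\begin{multline}\label{det}
\det a|_{y_4=0}=d_1y_1^5+d_2y_2^5+d_3y_3^5\\
-(dd_2+2d_2+2)y_1y_3y_2^3+(d_2+2d+2)y_1^2y_3^2y_2.
\end{multline}

\begin{proposition}\label{finite}
The matrix $a$ is proper. If $\varepsilon=1$, its corank is at most 2 on the coordinate planes.
\end{proposition}

\begin{proof}
The polynomial (\ref{det}) is never zero. We first look at the points of $\Sigma$, other than $p_4$, where $\varepsilon y_4=0$. If exactly one of $y_1,y_2,y_3$ vanishes, a reordering makes $a$ tridiagonal, with nonzero entries next to the diagonal. If two vanish, $a$ contains two invertible $2\times2$ blocks. In both cases the corank is at most 1. So $y_1y_2y_3\ne0$.

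Set $y_2=1$ and $D=d_4y_4$. Eliminating the rows and columns $0$ and $2$ leaves
$$\begin{pmatrix}
d_2-2y_1y_3+Dy_1^2&Dy_1y_3-y_3^2&-y_1^2\\
Dy_1y_3-y_3^2&d_1y_1+Dy_3^2&1-y_1y_3\\
-y_1^2&1-y_1y_3&d_3y_3
\end{pmatrix}.$$
This matrix is not zero, which proves the second claim. If it has rank 1, then $d_3\ne0$, and $u=y_1y_3$, $v=d_3y_3^3/y_1^2$, $w=Dy_1/y_3$ satisfy
$$v(w-1)=u-1,\qquad v(d_2-2u+uw)=u^2,\qquad u(d+vw)=(1-u)^2.$$
Hence $v(d_2-u)=u$ and $u(d+v+1)=1$, and so
$$du^2-\bigl(1+(d+1)d_2\bigr)u+d_2=0.$$
This polynomial in $u$ is never identically zero. There are thus finitely many triples $(u,v,w)$, and $\Sigma$ is finite when $\varepsilon=0$.

Let $\varepsilon=1$, and suppose that $\Sigma$ is infinite. Then it meets the plane $y_4=0$, where $w=0$. We obtain
\begin{equation}\label{dv}
d_2=\frac{1-v^2}v,\qquad d_1d_3=\frac{v^2}{1-v}\qquad\text{for some }v\ne0,1.
\end{equation}
By symmetry all $d_k\ne0$, so $G$ acts freely on the quintic $\Delta=\{\det a=0\}$. An invariant surface of degree less than 5 contains a fixed point. Hence $\Delta$ is an orbit of five planes, or it is integral.

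\medskip\noindent{\bf Case 1: five planes.}\\
We have
$$\prod_{\zeta^5=1}(\zeta\xi_1+\xi_2+\zeta^{-1}\xi_3)=\xi_1^5+\xi_2^5+\xi_3^5-5\xi_1\xi_3\xi_2^3+5\xi_1^2\xi_3^2\xi_2.$$
Comparing with (\ref{det}) gives $(dd_2+2d_2+2)^2=5d_2(d_2+2d+2)$. By (\ref{dv}) this becomes
$$(v^2+v-1)^2(v^2-4v-1)=0.$$
The first factor gives $d_2=1$. The second gives $d_2=-4$ and $d_1d_3\notin\mathbb Q$. By symmetry all $d_k$ lie in $\{1,-4\}$, so the second factor cannot occur and all $d_k=1$.

A discrete Fourier transform now turns $a$ into a diagonal matrix with entries $\ell_0,\dots,\ell_4$, any three of which are independent. By Lemma \ref{fibre}, the cubic $q_i$ vanishes on the four lines $\ell_i=\ell_j=0$. So $q_i=\ell_ig_i$, and the corresponding relation is $\ell_i(z_i+g_i)=0$. This is impossible, since $R$ is a domain and $z_i$ is a minimal generator.

\medskip\noindent{\bf Case 2: $\Delta$ is integral.}\\
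The curves in $\Sigma$ lie in the singular locus of $\Delta$, and their total degree is divisible by 5. So a general plane section has at least five singular points. The surface $\Delta$ is not rational, because $G$ acts freely on its minimal resolution. By Section \ref{known} (8) it is an elliptic scroll. It is not a cone, as the vertex would be fixed. The plane section has exactly five singular points, which lie in $\Sigma$ and are nodes or ordinary cusps.

Near each of them, $a$ reduces to a symmetric $2\times2$ matrix on the plane. Its entries generate the maximal ideal. Otherwise they would lie in $(\xi,\eta^2)$ for suitable local coordinates, and the determinant, being in $(\xi,\eta^2)^2$, would have a worse singularity. So $I\OO_\Delta$ is the conductor of $\Delta$ outside a finite set.

On the resolution, the conductor has class $H-K$ up to exceptional curves, where $H$ is the plane section. Its degree on a general ruling is 3. So on this line the entries of $\adj a$ have a greatest common divisor $g$ of degree 3. But there $\adj a$ is symmetric of rank 1, hence equal to $g\,\psi\psi^T$ for a vector of forms $\psi$. This gives $4=3+2\deg\psi$, a contradiction.
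\end{proof}

Give $f_i$ the character $-i$, so that $q$ is invariant. By Proposition \ref{count}, the number of conditions on $q$ is the dimension of the invariant part of $\bigoplus_p\overline M_p(3)$. A free orbit of points $p$ contributes $c_p$.

\begin{lemma}\label{special}
If $p_4$ is special, there are at least 7 conditions on $q$ when $d_2\ne0$, and at least 6 when $d_2=0$.
\end{lemma}

\begin{proof}
Put $p=p_4$. The length of $\Sigma$ is 20 and $\sigma_p\ge10$, so all other points of $\Sigma$ have corank 2. They contribute $2(20-\sigma_p)/5$ conditions. The space $H^0(\OO_\Sigma(3))=P_3$ is a multiple of the regular representation. Hence so are $\OO_{\Sigma,p}$ and its dual $\Lambda^2M_p$.

We work in the chart $y_4=1$, where $y_k$ has character $k+1$ and $q$ has character 3. By Section \ref{known} (6), the sheaf of $(\Lambda^2M)(2)$ is $\omega_\Sigma$, and this identification is equivariant because $\det a$ is invariant. So the duality between $\OO_{\Sigma,p}$ and $\Lambda^2M_p$ pairs characters whose sum is 2.

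Repeat the proof of (\ref{key}) in character 3, with $f=f_4$, which has character 1. The image of $u\mapsto u\wedge f_4$ is the part of $f_4\wedge M_p$ of character 4. The multiples of $f_4$ in the kernel have coefficients of character 2, and these are dual to character 0. Thus $p$ contributes at least
$$2\sigma_p/5-\dim\mathcal N^{(4)}-\dim\mathcal N^{(0)}$$
conditions, where the superscripts denote eigenspaces of $\mathcal N=\Lambda^2(M_p/f_4)$.

In $M_p/f_4$ we have $f_2=-y_2f_0-y_3f_1$, and the other relations are
\begin{align*}
\rho_0&=y_1f_1+y_3f_3+y_2f_2,&\rho_1&=y_1f_0+d_2y_2f_1+y_3f_2,\\
\rho_3&=y_3f_0+d_1y_1f_3,&\rho_4&=y_2f_3+y_1f_2.
\end{align*}
Write $f_{ij}=f_i\wedge f_j$. The module $\mathcal N$ is generated by $f_{01},f_{03},f_{13}$, of characters $4,2,1$. Wedging the relations with $f_0,f_1,f_3$ shows that all products $y_kf_{ij}$ lie in $\mm^2\mathcal N$, except possibly $y_2f_{01}$, and that $d_2y_2f_{01}\in\mm^2\mathcal N$. If $d_2\ne0$, then $\mm\mathcal N=0$ and we lose at most one condition.

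In any case $\mm^k\mathcal N$ is generated by $y_2^kf_{01}$ for $k\ge1$. The relation $\rho_0\wedge f_1$ gives $y_2^2f_{01}=-y_3f_{13}$. Hence $y_2^3f_{01}\in y_3\mm^2\mathcal N\subset\mm^4\mathcal N$, and $\mm^3\mathcal N=0$. The elements $y_2f_{01}$ and $y_2^2f_{01}$ have characters 2 and 0, so we lose at most two conditions.
\end{proof}

\begin{theorem}\label{ThmB}
The moduli space of numerical Campedelli surfaces with torsion group $\ZZ/5$ is irreducible and unirational of dimension 6. All these surfaces have fundamental group $\ZZ/5$.
\end{theorem}

\begin{proof}
Let $\mathcal A$ be the set of matrices $\alpha$ given by Lemma \ref{camp}. By Proposition \ref{finite}, Corollary \ref{line} applies to all of them. Each surface accounts for $4+15+1-1=19$ parameters. By Section \ref{known} (1), every component of the moduli space is dominated by a component of $\mathcal A$ of dimension at least 25.

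Suppose that no point is special, and that $a(p)$ has corank at least 3 for some $p$. As $\Sigma$ has length 20, it is the orbit of $p$, with $\sigma_p=4$, corank 3 and $j_p=1$. So there are at least 6 conditions on $q$. No coordinate of $p$ vanishes, hence $p$ and $a(p)$ determine $a$. The quadratic form $a(p)$ factors as
$$\Bigl(\sum_{i\ne0}a_{0i}(p)w_i\Bigr)\Bigl(2w_0+\sum_{i\ne0}r_iw_i\Bigr),$$
and $a_{14}=a_{23}=0$ imposes two conditions on the $r_i$. These matrices $a$ thus depend on at most $3+4+2=9$ parameters. With Lemma \ref{special} we get the following upper bounds.
$$\begin{array}{l|c|c|c}
&a&q&\alpha\\ \hline
\text{corank at most 2 everywhere}&12&12&25\\
\text{an orbit of corank 3}&9&14&24\\
\text{a special point, }d_2\ne0&10&13&24\\
\text{a special point, }d_2=0&9&14&24
\end{array}$$

In the first row the pairs $(a,q)$ with $q\wedge M=0$ form a vector bundle of rank 12 over an open subset of $\CC^{12}$. As in the proof of Theorem \ref{ThmA}, there is at most one component of $\mathcal A$ of dimension at least 25, and it is rational of dimension 25. Nonemptiness and the claim on the fundamental group follow from Section \ref{known} (5) and (1).
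\end{proof}

\begin{thebibliography}{99}

\bibitem{BCP} I. Bauer, F. Catanese, R. Pignatelli, \emph{Surfaces of general type with geometric genus zero: a survey}, in: Complex and differential geometry, Springer Proc. Math. 8 (2011), 1--48.

\bibitem{Bo} E. Bombieri, \emph{Canonical models of surfaces of general type}, Publ. Math. IH\'ES 42 (1973), 171--219.

\bibitem{Cas} G. Castelnuovo, \emph{Sulle superficie algebriche le cui sezioni piane sono curve ellittiche}, Rend. Accad. Lincei (5) 3 (1894).

\bibitem{Bab} F. Catanese, \emph{Babbage's conjecture, contact of surfaces, symmetric determinantal varieties and applications}, Invent. Math. 63 (1981), 433--465.

\bibitem{Cat} F. Catanese, \emph{Commutative algebra methods and equations of regular surfaces}, Lecture Notes in Math. 1056 (1984), 68--111.

\bibitem{Mod} F. Catanese, \emph{On the moduli spaces of surfaces of general type}, J. Differential Geom. 19 (1984), 483--515.

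\bibitem{CCO} F. Catanese, P. Cragnolini, P. Oliverio, \emph{Surfaces with $K^2=\chi=2$ and special nets of quadrics in 3-space}, Contemp. Math. 162 (1994), 77--128.

\bibitem{CD} F. Catanese, O. Debarre, \emph{Surfaces with $K^2=2$, $p_g=1$, $q=0$}, J. Reine Angew. Math. 395 (1989), 1--55.

\bibitem{CP} F. Catanese, R. Pignatelli, \emph{Fibrations of low genus, I}, Ann. Sci. \'Ecole Norm. Sup. (4) 39 (2006), 1011--1049.

\bibitem{Ci} C. Ciliberto, \emph{Canonical surfaces with $p_g=p_a=4$ and $K^2=5,\dots,10$}, Duke Math. J. 48 (1981), 121--157.

\bibitem{Co} S. Coughlan, \emph{Extending symmetric determinantal quartic surfaces}, Geom. Dedicata 172 (2014).

\bibitem{DR} E. Dias, C. Rito, \emph{$\mathbb Z/2$-Godeaux surfaces}, arXiv preprint (2020).

\bibitem{En} F. Enriques, \emph{Le superficie algebriche}, Zanichelli, Bologna, 1949.

\bibitem{Jo} T. J\'ozefiak, \emph{Ideals generated by minors of a symmetric matrix}, Comment. Math. Helv. 53 (1978), 595--607.

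\bibitem{MP} M. Mendes Lopes, R. Pardini, \emph{Numerical Campedelli surfaces with fundamental group of order 9}, J. Eur. Math. Soc. 10 (2008), 457--476.

\bibitem{MPR} M. Mendes Lopes, R. Pardini, M. Reid, \emph{Campedelli surfaces with fundamental group of order 8}, Geom. Dedicata 139 (2009), 49--55.

\bibitem{MoP} D. Mond, R. Pellikaan, \emph{Fitting ideals and multiple points of analytic mappings}, Lecture Notes in Math. 1414 (1989), 107--161.

\bibitem{Su} P. Supino, \emph{A note on Campedelli surfaces}, Geom. Dedicata 71 (1998), 19--31.

\end{thebibliography}

\end{document}
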